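\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bd}{\mathbf d}
\newcommand{\sY}{\mathsf Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fS}{\mathfrak S_3}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spt}{Spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\di}{div}

\title{Surjectivity of Gluing along Harvey--Lawson Singularities in All Dimensions}
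\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.}
Imagi proved that Joyce's gluing construction accounts for all special Lagrangian smoothings of a compact special Lagrangian $3$-fold with a single Harvey--Lawson singular point. We determine all nearby special Lagrangian cycles in every dimension $m\ge3$, for any number of singular components, and in families of almost Calabi--Yau manifolds. The singularities are modelled on the product of the Harvey--Lawson $T^2$-cone with $\R^{m-3}$, so they are not isolated when $m>3$.

The period map identifies a full neighbourhood in the space of cycles with a neighbourhood of the vertex of an explicit polyhedral cone. On the way we classify the entire cycles asymptotic to the model, which confirms a conjecture of Ye.

\section{Introduction}\label{intro}
Our main result is a complete description of the special Lagrangian cycles near a compact one whose singularities are of Harvey--Lawson type. We first recall what is known for isolated singularities.

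Let $M$ be a compact manifold of dimension $2m\ge6$ with an almost Calabi--Yau structure $\si=(\om,J,\Om)$, that is, a K\"ahler structure together with a nowhere-vanishing holomorphic $m$-form. A \emph{special Lagrangian cycle} is a locally integral current without boundary whose oriented tangent planes are special Lagrangian almost everywhere. We use the weak topology, which here agrees with the varifold topology \cite[\S2]{I1}. A point of the support is \emph{regular} if near it the cycle is a submanifold with multiplicity one, and \emph{singular} otherwise.

Joyce \cite{J} smooths cycles with isolated conical singularities by gluing in asymptotically conical models, and Imagi \cite{I2} has relaxed the hypotheses of that construction. Imagi \cite{I1} showed that it gives all nearby smoothings in the following case: $m=3$, the structure $\si$ is fixed, and there is exactly one singular point, modelled on the Harvey--Lawson $T^2$-cone. We remove the restrictions on $m$, on $\si$ and on the number of singularities.

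Put $k=m-3$ and write the points of $\C^m=\C^3\times\C^k$ as $p=(z,x+iy)$. The subspace $\R^k=\{z=0,\,y=0\}$ is called the \emph{axis}, and we put $p^\perp=(z,y)$. The diagonal torus $T^2\subset SU_3$ has the moment map
\[\mu(z)=\tfrac12(|z_1|^2,|z_2|^2,|z_3|^2)\in\ft^*=\R^3/\R(1,1,1)=H^1(T^2;\R),\]
where $a\in\ft^*$ corresponds to $[\sum a_j\,d\arg z_j]$. Let $\sY\subset\ft^*$ be the union of the three closed rays spanned by $(1,0,0)$, $(0,1,0)$ and $(0,0,1)$. For $a\in\sY$ define
\[L_a=\{z\in\C^3:\mu(z)=a,\ z_1z_2z_3\in[0,\infty)\},\qquad\bL_a=L_a\times\R^k.\]
These are special Lagrangian \cite[III.3.A]{HL}. The set $C=L_0$ is the $T^2$-cone, and we write $\bC=C\times\R^k$. For $a\ne0$ the set $L_a$ is a smooth copy of $S^1\times\R^2$. Our classification of local models is:

\begin{thm}\label{entire}
Let $W$ be a special Lagrangian cycle in $\C^m$ such that $R_n^{-1}W\to\bC$ for some sequence $R_n\to\infty$. Then $W$ is a translate of $\bL_a$ for some $a\in\sY$.
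\end{thm}

For $k=0$ this is \cite[Theorem 1.1]{I1}. For $k\ge1$ it is Conjecture 1.8 of Ye \cite{Ye}, who proved it for exact $W$.

Now let $X$ be a special Lagrangian cycle in $M$ with connected support and with singular set $S\ne\emptyset$. Our only hypothesis is that \emph{at each point of $S$ some tangent cone is $\bC$, with multiplicity one, in a special unitary frame}. We shall see in \S\ref{global} that $S$ is a finite disjoint union of closed connected $k$-manifolds $S_i$, and that the regular part $X_\reg$ retracts onto a compact domain $Z$. Each $S_i$ is linked by a small torus $T_i\subset Z$. The group $H^1(T_i;\R)$ is identified with $\ft^*$ up to the permutation group $\fS$, which preserves $\sY$.

A cycle $V$ near $X$ contains a small normal graph over $Z$. Each loop $\gamma$ in $Z$ is joined to its image $\gamma_V$ in this graph by a thin cylinder with boundary $\gamma_V-\gamma$. The symplectic areas of these cylinders define the \emph{period} $P(V)\in H^1(X_\reg;\R)$.

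\begin{thm}\label{main}
The map $P$ is a homeomorphism from a neighbourhood of $X$ in the space of all special Lagrangian cycles of $(M,\si)$ onto a neighbourhood of $0$ in the polyhedral cone
\[\{\beta\in H^1(X_\reg;\R):\beta|_{T_i}\in\sY\text{ for every }i\}.\]
\end{thm}

We now let the structure vary. For a cycle of a nearby structure $\si'=(\om',J',\Om')$, the $\om'$-areas of the cylinders are the integrals $\int_\gamma\beta$ of a $1$-form $\beta$ on $Z$ with $d\beta=-\om'|_Z$. Its class $[\beta]$ modulo exact forms is well defined, and we put $P(\si',V)=(\si',[\beta])$. For any pair $(\si',[\beta])$ with $d\beta=-\om'|_Z$ define
\[Y_i=[(\lambda'+\beta)|_{T_i}]\in\ft^*,\]
where $\lambda'$ is a primitive of $\om'$ on a ball containing $T_i$. Let $\mathcal B$ be the space, with the $C^\infty$ topology, of those pairs for which $\si'$ is almost Calabi--Yau, $\int_X\im\Om'=0$, and every $Y_i$ lies in $\sY$. Theorem \ref{main} is the case $\si'=\si$ of:

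\begin{thm}\label{family}
The map $P$ is a homeomorphism from a neighbourhood of $(\si,X)$, in the space of all pairs consisting of an almost Calabi--Yau structure and a special Lagrangian cycle, onto a neighbourhood of $(\si,0)$ in $\mathcal B$. In this neighbourhood the following hold.
\begin{itemize}
\item[\rm(i)] If $Y_i\ne0$ then $V$ has no singular point near $S_i$.
\item[\rm(ii)] If $Y_i=0$ then the singular set of $V$ near $S_i$ is a $C^{1,1/3}$ graph over $S_i$, and the tangent cones along it are copies of $\bC$.
\item[\rm(iii)] Let $(\si_n,V_n)\to(\si,X)$, let $p_n\in\spt V_n$ tend to a point of $S_i$, and let $r_n\to0$. Then a subsequence of $r_n^{-1}(V_n-p_n)$ converges to a plane or, in a suitable frame, to a translate of $\bL_a$ with $a=\lim r_n^{-2}Y_i(V_n)$.
\end{itemize}
\end{thm}

The inverse of $P$ is constructed by gluing $\bL_{Y_i}$ along $S_i$, so every nearby cycle arises in that way. No relation between the sizes of the necks is assumed, and some necks may stay closed.

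If $m=3$ and $S$ is a point, then $H^1(X_\reg;\R)$ maps onto a line in $\ft^*$ \cite[Lemma 10.1]{J}. The cone in Theorem \ref{main} is then a linear space or a half-space, which is the dichotomy of \cite{I1}. For several points the theorem accounts for the interactions considered in \cite[\S10.3]{J}. In any dimension, $X$ is a limit of non-singular cycles of $(M,\si)$ if and only if some class $\beta$ has $\beta|_{T_i}\in\sY\setminus\{0\}$ for all $i$. For $m>3$ there is also a monodromy obstruction. If $\pi_1(S_i)$ permutes the three rays of $\sY$ transitively, then $Y_i=0$, and the singularity survives all small deformations of both $X$ and $\si$.

The other stable cones known to us are Ohnita's cones \cite{O} over $SU_3/SO_3$, $SU_3$, $SU_6/Sp_3$ and $E_6/F_4$. We show in Theorem \ref{other} that they and their cylinders cannot be smoothed at all. We do not prove an analogue of Theorem \ref{main} for an arbitrary stable cone.

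The closest work on non-isolated singularities concerns \emph{exact} cycles in flat space. Collins and Li \cite{CL} proved uniqueness of certain cylindrical tangent cones, and Ye \cite{Ye} proved that the singular set near a stable cylinder is a $C^{1,\alpha}$ graph. Both follow Simon's scheme \cite{S2}, and control the region near the axis by two kinds of harmonic function, the Liouville potential and the coordinates $y$. Our cycles have no Liouville potential. In its place we use $\mu$, as Imagi did for $k=0$. Keeping the centre of the iteration in a prescribed slice is an idea of \cite{Ye}. Stopping the iteration at the scale of a neck is in the spirit of Edelen and Spolaor \cite{ES}.

The paper is arranged as follows. In \S\ref{gmt} we collect facts from geometric measure theory. In \S\ref{blow} we prove a decay estimate, and in \S\ref{class} we deduce a regularity theorem and Theorem \ref{entire}. These are applied to $X$ in \S\ref{global}. Uniqueness is proved in \S\ref{overlap} and existence in \S\ref{glue}. Ohnita's cones are treated in \S\ref{remarks}.

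\section{Calibrated Cycles}\label{gmt}
We shall need non-integrable backgrounds. A \emph{structure} is a smooth triple $\si=(\om,J,\Om)$ in which $\om$ is symplectic, $J$ is a compatible almost complex structure, and $\Om$ is an $(m,0)$-form of the standard length for the metric $\om(\cdot,J\cdot)$. An almost Calabi--Yau structure is regarded as a structure by writing its holomorphic form as $\psi^m\Om$ with $\psi>0$. The flat structure on $\C^m$ is $\si_0=(\om_0,J_0,\Om_0)$. When we dilate by $t$ we multiply $\om$ by $t^2$ and $\Om$ by $t^m$. The letter $K$ denotes constants which may change from line to line.

A \emph{$\si$-cycle} is a locally integral cycle $V$ on whose tangent planes $\re\Om$ equals $1$. These planes are Lagrangian. Since $\re\Om$ has comass $1$, the first variation of $V$ is $\delta V(\xi)=V(\iota_\xi d\re\Om)$. So $V$ has mean curvature at most $K|d\Om|$, and the monotonicity formula and Allard's theorem apply \cite{A,S1}. We use the following standard consequences freely.

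Let $\si_n\to\si$ in $C^0$ and let $V_n$ be $\si_n$-cycles of locally bounded mass. Then a subsequence converges to a $\si$-cycle, and the mass measures converge. The mass bound is automatic for a weakly convergent sequence. If $\si_n\to\si$ in $C^4$, then the supports converge, and the convergence is $C^{1,1/2}$ near regular points of the limit. It is smooth there if $\si_n\to\si$ smoothly.

A structure on the ball $B_2\subset\C^m$ is \emph{normalized} if $\om=\om_0$ and $\si(0)=\si_0$. For such a structure and a $\si$-cycle $V$ put
\[\kappa=\|\si-\si_0\|_{C^4(B_2)},\qquad
\bd(V)=\sup\{(V-\bC)(\chi):\chi\in C^1_c(B_2),\ \|\chi\|_{C^1}\le1\}.\]
Let $\cQ$ be the span of the constants, the real linear functions and the trace-free Hermitian forms on $\C^m$. The Hamiltonian vector field $X_q$ of $q\in\cQ$, defined by $\iota_{X_q}\om_0=-dq$, generates motions in $SU_m\ltimes\C^m$.

\begin{lem}\label{mean}
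Let $\kappa$ and $\bd(V)$ be small, and let $q\in\cQ$ satisfy $|dq|\le1$ on $B_2$. Then $|\Delta_Vq|\le K\kappa$ weakly, and
\[\sup_{B_{3/4}\cap\spt V}|q|\le K\Bigl(\int_{B_1}q^2\,d\|V\|\Bigr)^{1/2}+K\kappa.\]
\end{lem}
\begin{proof}
The Euclidean Hessian of $q$ has trace zero on every Lagrangian plane. The first claim therefore follows from the first variation formula for the fields $\phi\operatorname{grad}q$. Hence $\pm q+K\kappa|p|^2$ are subharmonic on $V$, and we apply the mean value inequality \cite{MS,S1} to their positive parts.
\end{proof}

\section{Analysis of Blowing-up near the Axis}\label{blow}
\subsection{The Excess}
Let $\mathfrak a=\ft\oplus\R^k$ be the Lie algebra of $T^2\times\R^k$, regarded as a space of vector fields. The Hamiltonians $h_\xi\in\cQ$ of its elements are given by $\mu$ and $-y$. For a cycle of a normalized structure define
\[E(V)^2=\min_{a\in\ft^*}\int_{B_1}\bigl(|\mu-a|^2+|y|^2\bigr)d\|V\|,\qquad D=E(V)+\kappa^{1/2}.\]
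Then $D\to0$ as $\kappa+\bd(V)\to0$. The following lemma is a local form of an argument in \cite[\S4]{I1}.

\begin{lem}\label{zero}
There is $\ep_1>0$ such that every $\si_0$-cycle $W$ with $\bd(W)\le\ep_1$ and $E(W)=0$ agrees in $B_{1/2}$ with $\bL_a$, for some $a\in\sY$ with $|a|\le10^{-3}$.
\end{lem}
\begin{proof}
On $B_1\cap\spt W$ we have $y=0$ and $\mu=a$ for a small constant $a$. Almost every tangent plane is Lagrangian and is annihilated by the forms $dh_\xi$, so it contains every $\xi\in\mathfrak a$. Contracting $\im\Om_0$ with a basis of $\mathfrak a$ gives a non-zero constant multiple of $d\nu$, where $\nu=\im z_1z_2z_3$. Thus $d\nu$ vanishes on the tangent planes. It follows that $W\llcorner\phi(\nu)$ is a cycle for smooth $\phi$, and then for bounded Borel $\phi$.

Outside a thin tube about the axis, $W$ is a connected graph over $\bC$, on which $\nu$ is a small constant $c$. The calibrated cycle $W\llcorner\{\nu\ne c\}$ has small mass in $B_{3/4}$. By monotonicity it misses $B_{1/2}$.

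Consider the fibre $\{\mu=a,\ \nu=c\}\subset\C^3$. It contains one $T^2$-orbit for each value of $\re z_1z_2z_3$, and $|z|$ increases with $|z_1z_2z_3|$ along it. If $c\ne0$ or $a\notin\sY$, all these orbits are two-dimensional and the fibre is smooth. Its product with $\R^k$ then meets $B_{1/2}$ in a connected manifold containing sheets near both $\bC$ and the reflected cone $(-C)\times\R^k$. By the constancy theorem $W$ contains both sheets, which is impossible.

So $c=0$ and $a\in\sY$. The constancy theorem now gives multiplicity $1$ on the part where $\re z_1z_2z_3>0$ and multiplicity $0$ on the part where $\re z_1z_2z_3<0$. The remaining part has measure zero.
\end{proof}

Put $\gamma=(\sqrt{33}-1)/2$, so that $7/3<\gamma<3$. The stability of $C$ enters through the next lemma, which is known; compare \cite{CL} and \cite[Lemma 2.4]{Ye}.

\begin{lem}\label{harm}
Let $u$ be harmonic on $\bC_\reg\cap B_{1/2}$, with $|u|\le1$. Then $u=u^0+u^1+u^2+u^+$, where $u^d$ is the restriction of an element of $\cQ$ which is homogeneous of degree $d$ and has norm at most $K$, and where
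$\int_{\bC\cap B_r}|u^+|^2\le Kr^{m+2\gamma}$ for $r\le1/2$.
\end{lem}
\begin{proof}
The axis has zero capacity, so $u$ has locally finite energy. Separation of variables writes $u$ as an orthogonal sum of homogeneous harmonic functions of finite energy and non-negative degree. Differentiation in $x$ preserves this class and lowers the degree by one. Each term is therefore a polynomial in $x$ whose leading coefficients are homogeneous harmonic functions on $C$.

The link of $C$ is a flat torus with eigenvalues $\sum_{i<j}(n_i-n_j)^2$, $n\in\mathbb Z^3$. The lowest are $0,2,6,8$, and they give the degrees $0,1,2,\gamma$. The first three eigenspaces are spanned by $1$, by $z_j$ and $\bar z_j$, and by $z_i\bar z_j$ with $i\ne j$. So no degree lies in $(2,\gamma)$ or is a non-integer below $2$. Moreover every leading part of total degree at most $2$ is that of an element of $\cQ$. Indeed, with $w=x+iy$, we use $\re(c\,\bar w_jz_i)$ for $x_j\re(cz_i)$, and $\re(w_j\bar w_l)-\delta_{jl}|z|^2/3$ for $x_jx_l$. Induction on the degree in $x$ finishes the proof.
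\end{proof}

\begin{prop}\label{decay}
There are $\theta\in(0,1/16)$, $\ep_0>0$ and $K$, depending only on $m$, with the following property. Let $\kappa,\bd(V)\le\ep_0$, and let $x_0$ be a point of the axis with $|x_0|\le1/4$. Then there is an affine symplectic map $G$, within $KD$ of the translation by $-x_0$, such that $\theta^{-1}G$ carries $(\si,V)$ to a normalized pair with
\[D_{\rm new}\le\theta^{1/3}D.\]
\end{prop}
\begin{proof}
The constants $\theta$ and $K$ will be fixed by the estimates below. Suppose that there are counterexamples $(\si_n,V_n)$ with $\kappa_n+\bd(V_n)\to0$. Then $D_n\to0$. Also $D_n>0$, since otherwise the translation itself works. We apply that translation, which does not change $\mu$ or $y$.

Let $a_n$ be the minimizing constant in $E(V_n)$. By Lemma \ref{mean}, the functions $(\mu-a_n)/D_n$ and $-y/D_n$ are bounded by $K$ on $B_{1/2}\cap\spt V_n$, and their Laplacians are $O(D_n)$. Along a subsequence they converge locally in $C^1$ to bounded harmonic functions $u_\xi$, $\xi\in\mathfrak a$, on $\bC_\reg\cap B_{1/2}$. The uniform bound shows that their $L^2$ norms do not concentrate on the axis.

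Let $\xi^T$ be the Euclidean projection of $\xi$ to a tangent plane of $V_n$. Both this plane and its orthogonal complement are Lagrangian, so
\begin{equation}\label{cocycle}
0=\om_0(\xi,\xi')=\om_0(\xi^T,\xi')+\om_0(\xi,\xi'^T)=\xi^Th_{\xi'}-\xi'^Th_\xi.
\end{equation}
In the limit $\xi u_{\xi'}=\xi'u_\xi$. Let $f_\xi$ be the part of $u_\xi$ of degree at most $2$ when $\xi\in\ft$, and of degree at most $1$ when $\xi\in\R^k$. Comparing degrees gives $\xi f_{\xi'}=\xi'f_\xi$.

We claim that there is $q\in\cQ$, of norm at most $K$, such that on $\bC$ the function $f_\xi-\xi q$ is constant for $\xi\in\ft$ and zero for $\xi\in\R^k$. Decompose everything into weights of $T^2$. For a weight $\alpha\ne0$ choose $\xi\in\ft$ with $\alpha(\xi)\ne0$, and take $f_\xi^\alpha/(i\alpha(\xi))$ as the corresponding component of $q$. In weight zero, $f_\xi$ for $\xi\in\ft$ is independent of $x$ and hence constant, while $f_{\partial/\partial x_j}=c_j+\sum_lb_{jl}x_l$ with $b$ symmetric. Here we take
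\[\sum c_jx_j+\tfrac12\sum b_{jl}\re(w_j\bar w_l)-\tfrac16(\operatorname{tr}b)|z|^2\in\cQ.\]
This proves the claim.

Let $g_n$ be the flow of $X_q$ at time $D_n$. Then $h_\xi\circ g_n=h_\xi-D_n\,\xi q+O(D_n^2)$. The transported structure is within $K\kappa_n$ of $\si_0$, so a linear symplectic map $\mathrm{id}+O(D_n^2)$ normalizes it. Let $G$ be the composite of the translation, $g_n$ and this map. Lemma \ref{harm} gives
\[\limsup E_{\rm new}/D_n\le K(\theta^{\gamma-2}+\theta),\]
and rescaling gives $\kappa_{\rm new}\le K\theta\kappa_n$. Since $\gamma-2>1/3$, this is a contradiction when $\theta$ is small.
\end{proof}

\subsection{Iteration}
Decrease $\ep_0$ so that $\ep_0\le\ep_1$ and so that every cycle as in Proposition \ref{decay} is a $C^1$-small graph over $\bC$ in $B_1\cap\{|p^\perp|>\theta/10\}$. Its \emph{local period} $Y(V)\in\ft^*$ is the class of a primitive of $\om$ on the graph over the torus $\bC\cap\{|z|=1/4,\ x=0\}$. Note that $Y(\bL_a)=a$.

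Suppose that $\kappa+\bd(V)$ is much smaller than $\ep_0$. A \emph{chain} is a sequence $V_0=V,V_1,\dots$ obtained by applying Proposition \ref{decay} repeatedly, with any choices $x_0,x_1,\dots$ of points on the axis. We call $V_j$ \emph{good} if $\bd(V_j)\le\ep_0$, and we stop at the first member that is not good. Write $V_j=\Phi_jV$ with $\Phi_j$ affine. Then
\begin{equation}\label{chain}
D_j\le\theta^{j/3}D_0,\qquad\theta^jd\Phi_j=\mathrm{id}+O(D_0),\qquad Y(V_j)=\theta^{-2j}Y(V).
\end{equation}
The last identity is for good $V_j$. It holds because the tori of two consecutive members are homotopic in the graphical region.

\begin{lem}\label{compact}
Let $\kappa_n+\bd(V^n)\to0$, and let $V^n_{j_n}$ be a good member of a chain starting at $V^n$. Then a subsequence of $V^n_{j_n}$ converges in $B_{1/2}$ to $\bL_a$, where $a=\lim\theta^{-2j_n}Y(V^n)\in\sY$ and $|a|\le10^{-3}$. If the next members are not good, then $a\ne0$.
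\end{lem}
\begin{proof}
By \eqref{chain}, Lemma \ref{zero} applies to any limit. If $a=0$, the next members converge to $\bC$ in $B_3$, because $B_{3\theta}(x_{j_n})\subset B_{7/16}$. They are then good for large $n$.
\end{proof}

\section{Classification of Local Models}\label{class}
\begin{thm}\label{regularity}
If $\kappa+\bd(V)$ is small enough, then $Y(V)\in\sY$. If $Y(V)\ne0$, then $V$ has no singular point in $B_{1/4}$. If $Y(V)=0$, then its singular set in $B_{1/4}\cap\{|x|<1/10\}$ is a graph over $\{|x|<1/10\}$ of $C^{1,1/3}$ norm at most $KD$, and a copy of $\bC$ is a tangent cone at each point of this graph.
\end{thm}
\begin{proof}
Lemma \ref{compact} and Allard's theorem give the following two facts, by contradiction.

\emph{(A) If a chain stops, then $Y(V)\in\sY\setminus\{0\}$.} Indeed, the last good members converge in $C^1$ on $B_{1/3}$ to $\bL_a$ with $a\ne0$. The circle of $T^2$ annihilated by $a$ bounds a disc in $\bL_a\cap B_{1/3}$, and hence also in the approximating Lagrangians. By Stokes' theorem their local periods lie in $\R a$. These periods tend to $a$, so they lie on the open ray through $a$.

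\emph{(B) Let $p$ be a singular point of a good $V_j$, with $|p|\le1/4$, and choose $x_j=x(p)$. Then $V_{j+1}$ is good, and the image of $p$ has norm at most $1/4$.} Indeed, a limit of such points is a singular point of $\bL_a$, so $a=0$ and $p^\perp\to0$.

We can repeat (B) indefinitely. The successive images of $p$ satisfy $|p_i^\perp|\le\theta|p_{i+1}^\perp|+KD_i$, so
\begin{equation}\label{near}
|p^\perp|\le KD_j\quad\text{for every singular point $p$ of a good $V_j$ with $|p|\le1/4$.}
\end{equation}
If some chain is infinite, then $\theta^{-2j}Y(V)$ is bounded and so $Y(V)=0$. With (A) and (B) this proves the first two assertions.

Now suppose that $Y(V)=0$. By (A) no chain stops, and $V_j\to\bC$ in $B_{1/2}$ by Lemma \ref{zero}. The linear maps $\theta^jd\Phi_j$ converge to some $G_\infty$, with error at most $KD_j$.

Given $|x^*|<1/10$, let $x_j$ be the point where the axis meets $\Phi_j\{x=x^*\}$. Then $|x_{j+1}|\le KD_j$, so these choices are allowed. The points $\Phi_j^{-1}(x_j)$ converge to a point $p$ with $x(p)=x^*$ and $\Phi_j(p)\to0$. Hence $\theta^{-j}(V-p)\to G_\infty^{-1}\bC$, and $G_\infty$ carries $\si(p)$ to $\si_0$. So each slice contains a singular point with the stated tangent cone.

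Finally let $p,p'\in B_{1/4}$ be distinct singular points. Take the chain that follows $p$ as in (B). Let $j$ be the largest index with $\theta^j\ge10|p'-p|$, or $j=0$ if there is none. Applying \eqref{near} to $\Phi_j(p)$ and $\Phi_j(p')$ gives
\[|(G_\infty(p'-p))^\perp|\le KD_0|p'-p|^{4/3},\]
where $G_\infty=\mathrm{id}+O(D_0)$ depends only on $p$. So each slice contains only one singular point, and the resulting graph satisfies the $C^{1,1/3}$ bound.
\end{proof}

\begin{prop}\label{limits}
Let $\si_n\to\si_0$ smoothly on $B_3$, and let $V^n$ be $\si_n$-cycles converging to $\bC$. Let $p_n\in\spt V^n$ tend to $0$, and let $r_n\to0$. Then a subsequence of $r_n^{-1}(V^n-p_n)$ converges on $\C^m$ to a plane of multiplicity one, or to a translate of $\bL_a$ with $a=\lim r_n^{-2}Y(V^n)$.
\end{prop}
\begin{proof}
By Darboux's theorem we may normalize $\si_n$, using diffeomorphisms that tend to the identity. Form the chain with $x_j=x(\Phi_j(p_n))$. Let $J_n\le\infty$ be the last index up to which all members are good and $|\Phi_j(p_n)|\le1/4$.

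Suppose first that $J_n<\infty$ and $r_n=o(\theta^{J_n})$. Apply Lemma \ref{compact} with $j_n=J_n$. By the maximality of $J_n$, either $a\ne0$ or $|\Phi_{J_n}(p_n)^\perp|\ge\theta/4-o(1)$. In both cases $\Phi_{J_n}(p_n)$ tends to a regular point of $\bL_a$. The convergence is $C^1$ there, so the limit at scale $r_n$ is a plane.

Otherwise $\theta^{J_n}\le Kr_n$ along a subsequence. For each large $R$ choose $j_n\le J_n$ with $R\le\theta^{j_n}/r_n\le R/\theta$. By Lemma \ref{compact} and \eqref{chain}, a subsequence of $r_n^{-1}(V^n-p_n)$ converges in $B_{R/5}$ to a translate of $\bL_a$, with $a$ as stated. We take a diagonal subsequence. By real analyticity the translates obtained for different $R$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Take $p\in\spt W$, and apply Proposition \ref{limits} with $V^n=R_n^{-1}W$, $p_n=p/R_n$ and $r_n=1/R_n$. The rescaled sequence is constantly $W-p$, which is not a plane.
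\end{proof}

\section{Global Consequences of \S\S\ref{blow}--\ref{class}}\label{global}
\subsection{The Singular Set and the Periods}
Let $(M,\si,X)$ be as in \S\ref{intro}. At each $p\in S$ some rescaling of $X$ in a Darboux chart satisfies the hypothesis of Theorem \ref{regularity}. Its local period is zero, because $p$ is singular. So $S$ is a compact $C^{1,1/3}$ submanifold of dimension $k$.

Let $\bC_p$ be the given tangent cone at $p$. Then
\begin{equation}\label{uniform}
r_n^{-1}(X-p_n)\to\bC_p\quad\text{whenever }p_n\in S,\ p_n\to p,\ r_n\to0.
\end{equation}
To see this, apply Proposition \ref{limits} to $s_n^{-1}(X-p)$, where $s_n\to0$ runs slowly through the scales that define $\bC_p$. The limit is singular at $0$ by Allard's theorem, so it is $\bC_p$.

In particular the tangent cones are unique and depend continuously on $p$. Put $d_S=\dist(\cdot,S)$. By \eqref{uniform}, the second fundamental form of $X$ is at most $K/d_S$, and a covering argument gives
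\begin{equation}\label{volume}
\|X\|\{d_S<t\}\le Kt^3.
\end{equation}

Choose $C^1$ submersions $f_j$ that define $S$ locally, and a partition of unity $\chi_j$. The blow-ups of $(\sum\chi_j|f_j|^2)^{1/2}$ at points tending to $p\in S$ converge, in $C^1$ off the axis, to a norm on $T_pM/T_pS$. By \eqref{uniform}, after smoothing off $S$ and extending, we obtain a function $\varrho$ on $M$, comparable to $d_S$, and a small $\delta>0$ with the following property: neither $\varrho$ nor $\varrho|_{X_\reg}$ has a critical point in $\{0<\varrho\le3\delta\}$. Put
\[Z=X\cap\{\varrho\ge\delta\}.\]
This is a deformation retract of $X_\reg$. It is connected, because $\spt X$ and $\bC_\reg$ are.

The stabilizer of $C$ in $U_3$ is $T^2\rtimes\fS$. For $p\in S$, the link of the transverse cone therefore gives a homotopy class of tori in $X_\reg$ near $p$, marked up to $\fS$ and locally constant in $p$. We push it into $Z$ along the gradient of $\varrho$. For a base point of $S_i$ this defines $T_i$.

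Let $(\si',V)$ be near $(\si,X)$. Theorem \ref{regularity} applies to $V$ in finitely many charts covering $S$, and $V$ is a smooth graph over $X$ elsewhere. Its local periods along $S_i$ equal $Y_i$, up to the marking and the scale of the chart. This shows that $Y_i\in\sY$, and proves parts (i) and (ii) of Theorem \ref{family}. Part (iii) is Proposition \ref{limits}, applied to $s_n^{-1}(V_n-p)$ with $p=\lim p_n$ and $s_n\to0$ slowly. Since $V$ is homologous to $X$, the imaginary part of the holomorphic form of $\si'$ has integral zero over $X$. Thus $P$ is a continuous map into $\mathcal B$.

\subsection{Reduction to Zero Periods}
\begin{lem}\label{reduce}
Let $(\si_n,[\beta_n])\to(\si,0)$ in $\mathcal B$. After transporting structures and cycles by diffeomorphisms tending smoothly to the identity, we may assume that $\beta_n=0$ and that, for some positive $\tau_n\to0$,
\begin{equation}\label{tau}
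\|\si_n-\si\|_{C^l}=O(\tau_n^3)\text{ for each }l,\qquad\om_n|_{X\cap\{d_S\ge\tau_n/2\}}=0.
\end{equation}
\end{lem}
\begin{proof}
Fix $t>0$. The homotopy formula extends a representative $\beta_n$ to $X\cap\{\varrho\ge t\}$, so that $d\beta_n=-\om_n$ there and $\beta_n\to0$ smoothly. Extend it further to $M$.

Let $v_s$ be Moser's vector field, defined by $\iota_{v_s}(\om_n+s\,d\beta_n)=-\beta_n$. Its flow carries $\om_n$ to $\om_n+s\,d\beta_n$. Along the flow, the $(\om_n+s\,d\beta_n)$-area of the cylinder from a fixed loop $\gamma\subset Z$ to a moving loop has derivative $-\int_\gamma\beta_n$. So at $s=1$ the period $[\beta_n]$ has become zero, the $Y_i$ are unchanged, and the symplectic form vanishes on $X\cap\{\varrho\ge t\}$. Finally let $t$ tend to zero slowly with $n$.
\end{proof}

From now on $\si_n$ and $\tau_n$ are as in \eqref{tau}. Choose Weinstein charts $\Psi_n$ for $(Z,\om_n)$, defined on a fixed thin neighbourhood of the zero-section of $T^*Z$, and converging smoothly to a chart for $(Z,\om)$. A $\si_n$-cycle near $X$ has period zero exactly when it is the graph of an exact $1$-form in $\Psi_n$.

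\section{An Overlapping Boundary Value Problem}\label{overlap}
\subsection{The Problem and its Linearization}
We shall obtain singular cycles as limits of smooth ones. Monodromy may forbid any smoothing, so we pass to a cover near $S$. That cover need not extend over $X$. We therefore couple it to $Z$ through overlapping boundary conditions, as in Schwarz's alternating method.

We may assume that there is a $C^1$ retraction $\pi_S$ of $U=\{\varrho<3\delta\}$ onto $S$. The markings of the tangent cones form a principal $\fS$-bundle $\wt S\to S$, which pulls back to a cover $\wt U\to U$. Put $A=X\cap\{\delta\le\varrho\le2\delta\}$. Let $\wt A$ and $\wt X$ be the preimages in $\wt U$ of $A$ and of $X\cap\{\varrho\le2\delta\}$.

Let $\si^*$ be a structure on the disjoint union of $\wt U$ and a neighbourhood of $Z$, whose symplectic form is $\om_n$ on the image of $\Psi_n$ and on its lift. A \emph{solution} for $\si^*$ consists of small functions $u\in C^3(Z)$ and $\wt u\in C^3(\wt A)$, a real number $c$, and a compactly supported integral current $N$ in $\wt U$, subject to three conditions.
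\begin{itemize}
\item In the lifted chart, $N$ is the graph of $d\wt u$ over $\wt A$. The boundary of $N$ is the part of this graph over $\{\varrho=2\delta\}$.
\item The form $\re(e^{ic}\Om^*)$ equals $1$ on the tangent planes of $N$ and of the graph of $du$.
\item Writing $\operatorname{av}$ for the average over the six sheets, we have
\begin{equation}\label{match}
\wt u=u\text{ on }\{\varrho=2\delta\},\qquad u=\operatorname{av}\wt u\text{ on }\{\varrho=\delta\},\qquad\int_Zu=0.
\end{equation}
\end{itemize}
The \emph{trivial solution}, for $\si$, is $(0,0,0,\wt X)$. Convergence to it means that $u,\wt u\to0$ in $C^3$, that $c\to0$, and that $N\to\wt X$ both weakly and in the Hausdorff distance of supports.

\begin{rem}\label{schauder}
In \eqref{match}, the boundary values on each piece are interior values on the other. So if $N$ is weakly close to $\wt X$, interior estimates followed by boundary Schauder estimates bound all derivatives of $u$ and $\wt u$. The same applies to differences of solutions.
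\end{rem}

\begin{lem}\label{linear}
{\rm(i)} A closed and coclosed $1$-form $\eta$ on $(\bL_a)_\reg$ with $|\eta|\le K|z|^{-5/4}$ is zero.

{\rm(ii)} Let $w$ on $Z$ and $\wt w$ on $\wt X_\reg$ satisfy \eqref{match} and $|d\wt w|\le K\varrho^{-5/4}$. Suppose that both solve $\psi^{-m}\di(\psi^m\nabla\,\cdot\,)=b$ for the same constant $b$. Then $w$, $\wt w$ and $b$ vanish.

{\rm(iii)} The conclusion of {\rm(ii)} also holds for any smooth second-order elliptic operators with positive symbol and no zeroth-order term, when $\wt X_\reg$ is replaced by a compact manifold with collar $\wt A$ and no closed component.
\end{lem}
\begin{proof}
(i) The periods of $\eta$ on the torus of radius $R$ are $O(R^{-1/4})$, and so they vanish. Since $H^1((\bL_a)_\reg)$ injects into $H^1(T^2)$, we have $\eta=dw$. Integrating from $|z|=\infty$, we may arrange that $|w|\le K|z|^{-1/4}$.

On a minimal Lagrangian we have $\Delta|z|^2=6$, and hence $\Delta|z|^{-1/2}\le-\frac14|z|^{-5/2}$. Fix $\ep>0$. The function $w-\ep(1+|z|^{-1/2})-\ep'|x|^2$ is negative outside a region $\{t\le|z|\le R\}$ independent of $\ep'>0$. For small $\ep'$ it is strictly subharmonic in that region, and it is negative for large $|x|$. So it is nowhere positive. Letting $\ep'\to0$ and then $\ep\to0$ gives $w\le0$. Likewise $w\ge0$.

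(ii) We may assume that $b\ge0$. Let $m_0$ be the maximum of $\wt w$ on $\{\varrho=2\delta\}$. Test the equation with $\chi_t\arctan(\wt w-m_0)_+$, where $\chi_t$ cuts off $\{\varrho<t\}$. By \eqref{volume} the term containing $d\chi_t$ is $O(t^{-5/4}t^{-1}t^3)$, which tends to zero. Hence $\wt w\le m_0$.

By \eqref{match} and the maximum principle, $w\le m_0$ on $Z$. But $w$ takes the value $m_0$ at an interior point of the connected manifold $Z$. So $w$ is constant, and then $w=0$, $b=0$ and $\wt w\le0$. The same argument applied to $-\wt w$ gives $\wt w=0$.

(iii) Use the ordinary maximum principle in place of the cut-off argument.
\end{proof}

\subsection{Uniqueness and an A Priori Estimate}
Distances and masses are now measured with the metric of $\si$. For $p\in\wt U$, let $\rho_N(p)$ be the supremum of the radii $r\le1$ such that, in $B_r(p)$, the current $N$ is a submanifold of multiplicity one, possibly empty or with boundary, whose second fundamental form is at most $1/r$. Given two solutions and a number $\tau\ge0$, put $\ell=\max(\rho_N,\tau)$ and
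\[\Lambda=\sup_{p\in\spt N'}\dist(p,\spt N)\,\ell(p)^{5/4}+\|u'-u\|_{C^3}+\|\wt u'-\wt u\|_{C^3}+|c'-c|.\]
We also put
\[\Theta_\tau(N)=\sup_{p,\ r>\tau}r^{-m-1}\int\bigl(r-\dist(p,\cdot)\bigr)_+\,d\|N\|.\]
By monotonicity $\Theta_0(\wt X)$ is finite.

A sequence $\si_n^*$ is \emph{controlled} if, for each $l\ge0$,
\[\sup\tau_n^l|\nabla^l(\si_n^*-\si)|\to0,\qquad
\sup_{d_S\ge10\tau_n}d_S^l|\nabla^l(\si_n^*-\si)|=O(\tau_n^3).\]
A solution $(u',\wt u',c',N')$ for $\si_n^*$ is \emph{admissible} if
\[\Lambda\le\tau_n^{9/4}\quad\text{and}\quad\Theta_{\tau_n}(N')\le\Theta_0(\wt X)+1,\]
where $\Lambda$ is computed from the trivial solution, with $\tau=\tau_n$.

\begin{prop}\label{compare}
{\rm(a)} Two sequences of solutions for $\si_n$ which converge to the trivial solution agree for large $n$.

{\rm(b)} A sequence of admissible solutions for controlled structures satisfies $\Lambda_n=o(\tau_n^{9/4})$. At any scales $r_n\ge\tau_n$ and about any points, the rescalings of $N_n'$ and of $\wt X$ have the same limits. In particular $\Theta_{\tau_n}(N_n')\le\Theta_0(\wt X)+o(1)$.
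\end{prop}
\begin{proof}
We begin with an observation about (b). The support of $N_n'$ lies within $\tau_n$ of $\wt X$. Over $\{\varrho\ge K\tau_n\}$, the nearest-point projection of $N_n'$ to $\wt X_\reg$ has locally constant degree, by the constancy theorem. The degree is $1$, as one sees over $\wt A$. Together with the bound on $\Theta_{\tau_n}$, this proves the claim about rescalings whenever $r_n/\tau_n\to\infty$. Once we know that $\Lambda_n=o(\tau_n^{9/4})$, the support lies within $o(\tau_n)$ of $\wt X$, and the same argument covers all $r_n\ge\tau_n$.

We now treat the two parts together. In (a) take $\tau=0$; by symmetry it is enough to show that $\Lambda_n=0$ for large $n$. So suppose that along a subsequence $\Lambda_n>0$ in (a), or $\Lambda_n\ge\tau_n^{9/4}/K$ in (b). In (b) we put $N_n=\wt X$.

\emph{First step: away from $\wt S$.} On compact subsets of $\wt X_\reg$, both $N_n$ and $N_n'$ converge smoothly to $\wt X$. So $N_n'$ is a normal graph over $N_n$, of height at most $K\Lambda_n\varrho^{-5/4}$. Divide this normal field, and the differences of $u$, $\wt u$ and $c$, by $\Lambda_n$. The quotients are locally bounded and satisfy linear elliptic equations with smoothly convergent coefficients. In (b) there is an error $O(\tau_n^3/\Lambda_n)=o(1)$.

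By Remark \ref{schauder} a subsequence converges smoothly, up to the boundary. Under $\om$ the limiting normal field corresponds to a closed $1$-form. This form is exact on $\wt A$, and hence on $\wt X_\reg$. By McLean's formula for the linearization \cite{M,J}, the limit is as in Lemma \ref{linear}(ii), so it vanishes.

Consequently there are points $p_n\in\spt N_n'$, converging to some $p\in\wt S$, such that
\[\dist(p_n,\spt N_n)\,\ell_n^{5/4}\ge\Lambda_n/2,\qquad\text{where }\ell_n=\ell(p_n)>0.\]
We have $\ell_n\to0$. Otherwise $N_n$ would have bounded curvature near $p$, and $\bC_p$ would be a union of planes.

\emph{Second step: the two limits agree.} Rescale by $\ell_n^{-1}$ about $p_n$, in a frame where $\bC_p=\bC$. Put $d_n=\dist(p_n,\spt N_n)/\ell_n\le1$. Let $W$ and $W'$ be subsequential limits of $N_n$ and $N_n'$. By Proposition \ref{limits}, $W$ is a translate of some $\bL_a$. It is not a plane, because $\rho_{N_n}(p_n)\le\ell_n$. By the choice of $p_n$,
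\begin{equation}\label{far}
\dist(q,W)\le K\dist(q,\text{axis of }W)^{-5/4}\qquad\text{for }q\in\spt W'.
\end{equation}

In (a), $W'$ is a plane or a translate of some $\bL_{a'}$, again by Proposition \ref{limits}. In (b) with $\ell_n=O(\tau_n)$, the opening observation shows that $W'$ has the tangent cone $\bC$ at infinity, so Theorem \ref{entire} makes it a translate of some $\bL_{a'}$. In both cases we use \eqref{far} as $|z|\to\infty$. It excludes a plane, and it forces the two axes to coincide. Comparing the values of $\mu$ then gives $|a-a'|\le K|z|^{-1/4}$, so $a=a'$. Thus $W'=W$. Since the supports converge, $0\in\spt W'$ and $d_n\to0$.

In (b) we have $d_n\ge(\tau_n/\ell_n)^{9/4}/K$, so the case $\ell_n=O(\tau_n)$ cannot occur. Hence $\tau_n=o(\ell_n)$, and the opening observation gives $W'=W$ and $d_n\to0$ directly. In all cases $\rho_{N_n}(p_n)=\ell_n$, so $0$ is a regular point of $W$.

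\emph{Third step: linearization on $W$.} On compact subsets of $W_\reg$, write the rescaled $N_n'$ as a normal graph over the rescaled $N_n$, and divide by $d_n$. The difference of the phases is at most $\Lambda_n\le2d_n\ell_n^{9/4}=o(d_n)$. In (b) the difference of the structures is $O(\tau_n^3)=o(d_n)$. In the limit we get a closed and coclosed $1$-form $\eta$ on $W_\reg$ with $|\eta(0)|=1$, which decays as in Lemma \ref{linear}(i). This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{family}}\label{glue}
We shall construct $\si_n$-cycles of period zero which converge to $X$.

\subsection{Opening All the Necks}
Over $\wt S$, the orthogonal complement of $TS\oplus JTS$ is a bundle $\mathcal E=\mathcal E_1\oplus\mathcal E_2\oplus\mathcal E_3$ with structure group $T^2$. The $Y_i$ define a locally constant function $\wt S\to\sY$.

Consider a component of $\wt S$ on which this function is zero. The $\mathcal E_1$-component $z_1$ of $\exp_{\pi_S(p)}^{-1}p$ is a section of $\pi_S^*\mathcal E_1$. For $\delta$ small it vanishes nowhere on the lift of $X_\reg\cap U$, by \eqref{uniform}. Smooth the bundle and the section. Choose a unitary connection for which $z_1/|z_1|$ is parallel near the lifts of $X\cap\{d_S\ge\tau_n/2\}$ and of the image of $\Psi_n$. A multiple of its curvature is a closed real $2$-form $\varpi_n$ which vanishes near those sets. We normalize it so that its integrals over discs spanning the linking tori are given by $[d\arg z_1]=(1,0,0)$. Over the other components of $\wt S$ put $\varpi_n=0$.

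Take $0<\ep\le\ep_n$, where $\ep_n(1+\|\varpi_n\|_{C^n})\le\tau_n^3$, and put $\om_{n,\ep}=\om_n+\ep\varpi_n$ on $\wt U$. Its periods on the linking tori form a locally constant function
\[a:\wt S\to\sY\setminus\{0\},\qquad|a|=O(\tau_n^3).\]

\begin{lem}\label{path}
For large $n$ there are smooth paths of structures $\si^s$, $0\le s\le1$, controlled uniformly in $s$ and $\ep$, such that:
\begin{itemize}
\item[\rm(i)] $\si^0$ has an admissible solution;
\item[\rm(ii)] on $\wt U$ we have $\om^s=\om_{n,\ep}-(1-s)d\zeta$, with $\zeta$ supported in $\{d_S<10\tau_n\}$;
\item[\rm(iii)] $\si^1\to\si_n$ smoothly as $\ep\to0$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\tau=\tau_n$. Call an object \emph{negligible} if, after dilation by $1/\tau$, it tends to zero with all its derivatives as $n\to\infty$, uniformly in the point and in $\ep$. Primitives and potentials are rescaled like $\om$.

\emph{First step: the model.} Give $\wt S$ and the $T^2$-bundle $\mathcal E$ smooth structures, and choose a connection with curvature $F$. There is a continuous isomorphism $I:T\wt S\oplus T^*\wt S\oplus\mathcal E\to TM|_{\wt S}$ which extends the differential of the inclusion, identifies $T^*\wt S$ with $JTS$, and carries $\bC$ to the tangent cones. Mollify the inclusion of $\wt S$, its induced metric and $I$ at scale $\tau$.

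Let $\pi:T^*\wt S\oplus\mathcal E\to\wt S$ be the projection, and let $v$ be the fibre variable. Our connection and the Levi-Civita connection split each tangent space of the total space as $\C^3\oplus\C^k$. This gives tensors $(\om_{\rm sp},J_{\rm sp},\Om_{\rm sp})$, where the sign of $\Om_{\rm sp}$ is fixed by the orientation of $X$. For these tensors the subbundle $\cL_a$ with fibre $\{0\}\times L_a$ is special Lagrangian. The minimal coupling form
\[\om_a=\om_{\rm sp}+\langle\mu-a,\pi^*F\rangle\]
is closed, and it equals $\om_{\rm sp}$ at every point of $\cL_a$.

Map the disc bundle $\{|v|\le7\tau\}$ into $\wt U$ by exponentiating the mollified $I$ along the mollified inclusion. By uniform continuity, near each point this map differs negligibly from a linear isometry. It is therefore an embedding, and we use it as an identification. The split tensors differ negligibly from $\si$, and $\om_a$ differs negligibly from $\om$.

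By \eqref{uniform} and the bound $|a|=o(\tau^2)$, the part of $\wt X$ in $\{\tau/2\le|v|\le6\tau\}$ is a negligible graph over $\cL_a$. After a negligible change of the embedding, $\wt X$ and $\cL_a$ coincide in $\{\tau\le|v|\le5\tau\}$. Call this common part $R$. Let $N$ be $\cL_a$ inside $\{|v|\le5\tau\}$ and $\wt X$ outside.

\emph{Second step: the symplectic form.} The closed form $e=\om_{n,\ep}-\om_a$ is negligible and vanishes on $R$. The radial homotopy gives $e=d\alpha_1+\pi^*e_0$ with $\alpha_1$ and $e_0$ negligible. On each fibre of $R\to\wt S$ the form $\alpha_1$ is closed, and its periods are $a-a=0$. Let $f$ be its fibrewise primitive of mean zero.

The form $\alpha_1|_R-df$ is horizontal, and its differential $-\pi^*e_0$ is basic. Since the fibres are connected, it equals $\pi^*\alpha_2$ for some $\alpha_2$ with $d\alpha_2=-e_0$. Both $f$ and $\alpha_2$ are negligible. Extend $f$ negligibly to the disc bundle, and put $\alpha=\alpha_1-\pi^*\alpha_2-df$. Then $d\alpha=e$ and $\alpha|_R=0$.

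Let $\chi$ be a cut-off function equal to $1$ for $|v|\le3\tau$ and to $0$ for $|v|\ge4\tau$. Put $\zeta=\chi\alpha$. The form $\om^0=\om_{n,\ep}-d\zeta$ is symplectic, equals $\om_a$ on $\{|v|\le3\tau\}$, and vanishes on $N$.

\emph{Third step: the remaining tensors.} At each point, the pairs $(J,\Om)$ compatible with a given symplectic form make up a submanifold of a vector space. Nearest-point projection onto it is smooth nearby. Project $\chi(J_{\rm sp},\Om_{\rm sp})+(1-\chi)(J_n,\Om_n)$ in this way, with respect to $\om^0$.

The phase $\vartheta$ of $N$ then vanishes for $|v|\le3\tau$ and is negligible where $d_S\le20\tau$. Outside $\{|v|\le4\tau\}$ it satisfies $d_S^l|\nabla^l\vartheta|=O(\tau^3)$. Extend $\vartheta$ off $N$ with the same bounds, and multiply $\Om$ by $e^{-i\vartheta}$. On the neighbourhood of $Z$, correct the phase of $\si_n$ in the same way. This defines $\si^0$.

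Now $(0,0,0,N)$ is a solution for $\si^0$. It is admissible, because $N$ differs from $\wt X$ only in $\{d_S<10\tau\}$, and there the two have the same limits at scale $\tau$. Finally, interpolate linearly from $\si^0$ to $(\om_{n,\ep},J_n,\Om_n)$ on $\wt U$, and to $\si_n$ near $Z$, and project again.
\end{proof}

\subsection{The Continuity Method}
\begin{prop}\label{exist}
For large $n$, every $\si^s$ in Lemma \ref{path} has an admissible solution.
\end{prop}
\begin{proof}
Proposition \ref{compare}(b) applies to arbitrary sequences of $s$ and $\ep$. So, for large $n$, every admissible solution satisfies both admissibility inequalities strictly. Moreover its current $N$ is a small graph over $\wt X\cap\{d_S\ge\tau_n/10\}$, and at scale $\tau_n$ it is as close as we like to the tangent cones along $\wt S$.

At that scale the structures are smoothly close to flat ones, so Theorem \ref{regularity} applies. To compute the local period, move the linking torus through the graphical region to $\wt A$, where $N$ is an exact graph. By Lemma \ref{path}(ii) the period is $a\ne0$. Hence $N$ is smooth. It has no closed component, since such a component would have too little mass at scale $\tau_n$ to satisfy the monotonicity formula.

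Fix such an $n$, and fix $\ep$. The set of $s$ for which there is an admissible solution contains $0$. It is closed, by Remark \ref{schauder} and the compactness theorem for currents.

To see that it is open, use Moser's theorem and Lemma \ref{path}(ii) to make the symplectic form independent of $s$ near a given value. Choose a Weinstein chart for $N$ which over $\wt A$ is the translate of $\Psi_n$ by $d\wt u$. We perturb $u$ by $w\in C^{3,1/2}(Z)$, perturb $N$ by $d\wt w$ with $\wt w\in C^{3,1/2}(N)$, and let $c$ vary.

The linearizations of the two phase equations in $w$ and $\wt w$ are elliptic and have no zeroth-order term. By solving the two Dirichlet problems, we reduce the boundary conditions in \eqref{match} to an operator on the boundary data of the form identity plus compact. So the index is zero. It stays zero when we add the unknown $c$ and the condition $\int_Zw=0$. The kernel vanishes by Lemma \ref{linear}(iii), and the implicit function theorem gives solutions for nearby $s$. They are admissible because the inequalities were strict.
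\end{proof}

\subsection{Completion of the Proof}
Take $s=1$ and let $\ep\to0$. The compactness used above gives an admissible solution for $\si_n$. By Proposition \ref{compare}(b), these solutions converge to the trivial one as $n\to\infty$.

The group $\fS$ acts on the solutions for $\si_n$. By Proposition \ref{compare}(a) it fixes ours for large $n$, so $N$ and $\wt u$ descend to $U$. By \eqref{match}, the difference $u-\wt u$ vanishes on $\partial A$. It solves a linear elliptic equation without zeroth-order term, so it vanishes on $A$. The two pieces therefore join to form a cycle $V_n$ for $(\om_n,J_n,e^{ic_n}\Om_n)$. This cycle has period zero, and $V_n\to X$.

Since $V_n$ is homologous to $X$, the number $e^{ic_n}\int_X\psi_n^m\Om_n$ is positive. The integral is real by the definition of $\mathcal B$, and $c_n\to0$. Hence $c_n=0$.

In view of Lemma \ref{reduce}, every sequence in $\mathcal B$ tending to $(\si,0)$ thus has, for large $n$, preimages tending to $(\si,X)$. So $P$ maps each neighbourhood of $(\si,X)$ onto a neighbourhood of $(\si,0)$.

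Next take two sequences tending to $(\si,X)$ with the same images under $P$. After Lemma \ref{reduce} they lift to solutions for $\si_n$, with $\wt u=u$ and $c=0$. By Proposition \ref{compare}(a) they eventually agree. So $P$ is injective on a small closed neighbourhood of $(\si,X)$. It is proper there, by the compactness theorem, and is therefore a homeomorphism onto its image. Parts (i)--(iii) were proved in \S\ref{global}. This proves Theorems \ref{family} and \ref{main}.\qed

\section{Remarks on Other Stable Cones}\label{remarks}
In this section $C\subset\C^l$, $l\ge3$, is a non-flat special Lagrangian cone with smooth link $\Sigma$, and $\bC=C\times\R^k$. Stability of $C$ means that its homogeneous harmonic functions of degree in $[0,2]$ are restrictions of elements of $\cQ$. The next theorem removes the exactness hypothesis from Ye's regularity and rigidity results \cite{Ye} for Ohnita's cones.

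\begin{thm}\label{other}
Let $C$ be stable, and let $\Sigma$ be an orbit of a compact connected semisimple group $H\subset SU_l$. If $\kappa+\bd(V)$ is small, then near $0$ the singular set of $V$ is a $C^{1,\alpha}$ graph over the axis, for some $\alpha>0$, and its tangent cones are copies of $\bC$. A special Lagrangian cycle in $\C^{l+k}$ with $\bC$ as a tangent cone at infinity is a translate of $\bC$.
\end{thm}
\begin{proof}
Let $\mu$ be the quadratic moment map of $H$. It vanishes on $C$, because $\Sigma$ is Legendrian. Put $E(V)^2=\int_{B_1}(|\mu|^2+|y|^2)\,d\|V\|$. We check the three places in \S\ref{blow} where the cone was used.

First, Lemma \ref{harm} holds with some $\gamma\in(2,3)$, by stability. In its proof $|z|^2/3$ is replaced by $|z|^2/l$.

Second, Lemma \ref{zero} holds with the conclusion $W=\bC$. Since $\Sigma$ is Legendrian, $H^\C$ has an open orbit in $\C P^{l-1}$. The invariant-theoretic quotient is then a point, and the Kempf--Ness theorem \cite{K} gives $\mu^{-1}(0)=\{\zeta s:\zeta\in\C,\ s\in\Sigma\}$. Comparing phases shows that $\zeta$ is determined up to a $2l$-th root of unity. So $\nu=(\im\zeta^l)^2$ is well defined, and it extends to a homogeneous $C^1$ function on $\C^l$.

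On $\mu^{-1}(0)\times\R^k$ the form $\im\Om_0$ is a constant multiple of $d\im(\zeta^l)\wedge\mathrm{vol}_\Sigma\wedge dx$. As before, $\nu$ is therefore a constant $c$ on $W\cap B_{1/2}$. If $c\ne0$, the constancy theorem gives a second sheet near $e^{\pm i\pi/l}C\times\R^k$, which is impossible. So $c=0$, and the constancy theorem gives $W=\bC$ in $B_{1/2}$.

Third, the left side of \eqref{cocycle} becomes $h_{[\xi,\xi']}$, and hence $\xi f_{\xi'}-\xi'f_\xi=f_{[\xi,\xi']}$. By Whitehead's lemma there is $q_1\in\cQ$ with $f_\xi=\xi q_1$ on $\bC$ for all $\xi$ in the Lie algebra of $H$. The functions $f_{\partial/\partial x_j}-\partial q_1/\partial x_j$ are then $H$-invariant, and so affine in $x$. They are removed as in the case of weight zero. Thus Proposition \ref{decay} holds with any positive exponent $\alpha<\min(\gamma-2,1/2)$ in place of $1/3$.

Every limit in Lemma \ref{compact} is now $\bC$, so no chain stops. The proofs in \S\ref{class} apply with all periods equal to zero.
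\end{proof}

\end{document}
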